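# The positive rates conjecture fails for monotone two-state cellular automata

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\varepsilon\in(0,\frac12)$ we construct a monotone Boolean cellular automaton on $\mathbb Z$ that has two distinct invariant measures when each output is flipped independently with probability $\varepsilon$. Thus monotone, translation-invariant, finite-range probabilistic cellular automata with positive rates need not be ergodic in one dimension. The phenomenon persists on an open set of transition probabilities.

## 1. Introduction

A two-state *probabilistic cellular automaton* (PCA) is a Markov chain $(\xi_t)$ on $\{0,1\}^{\mathbb Z}$. Given $\xi_{t-1}$, the sites are updated independently, and $\xi_t(x)=1$ with probability $\varphi(\xi_{t-1}(x+\cdot))$. The rule $\varphi$ is *local*: it depends on finitely many coordinates. The PCA has *positive rates* if $0<\varphi<1$. It is *monotone*, or *attractive*, if $\varphi$ is nondecreasing.

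**Previous results.** The positive rates conjecture asserted that all one-dimensional systems with positive rates are ergodic.

- Gács [3, 4] refuted it with automata that have very large alphabets and are not monotone. The recent example [11] uses his construction as a black box.
- Gray proved it for attractive two-state *nearest-neighbour* systems in continuous time [7], and treated nearest-neighbour rules in discrete time in [8]. See [5] for a survey, and [9, 10] for other ergodic classes.
- Toom [13] gave monotone non-ergodic examples in dimension at least two. They need both a rule and its dual to erode finite islands, which is impossible in dimension one [5, 6].
- Tsirelson [1] stored a bit in one dimension with a rule that varies in space and time.

To our knowledge it has remained open whether monotonicity forces ergodicity in one dimension beyond nearest neighbours. We settle this in discrete time.

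**Theorem.** *For every $\varepsilon\in(0,\frac12)$ there are a monotone local function $f:\{0,1\}^{\mathbb Z}\to\{0,1\}$, a number $\eta>0$ and an event $\mathcal E$ depending on finitely many sites with the following property. If a local rule $\varphi$ satisfies*
$$|\varphi-\varepsilon-(1-2\varepsilon)f|\le\eta,$$
*then the chains started from all zeros and from all ones satisfy*
$$\mathbb P^{\mathbf 0}(\xi_t\in\mathcal E)\le\tfrac14,\qquad \mathbb P^{\mathbf 1}(\xi_t\in\mathcal E)\ge\tfrac34\qquad\text{for all }t\ge0 .$$
*In particular, the monotone positive-rate PCA $\varphi=\varepsilon+(1-2\varepsilon)f$ has more than one invariant measure.*

The function $f$ depends on $\varepsilon$, and its range is enormous. The proof uses synchronous updating and does not settle the continuous-time question. It does not use Gács's theorem.

**Method and credit.** Makur, Mossel and Polyanskiy [12] showed that a *random* directed acyclic graph of majority gates remembers a bit once its layers grow enough to make failures summable. We make a monotone automaton generate such a graph from its own noise, at every scale. Hierarchical self-simulation is due to Gács [3, 4], following Kurdyumov. Self-referential programs with growing scale ratios also appear in [2].

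A monotone rule cannot recognise and erase corrupted data, because a region full of ones contains every legitimate pattern. We therefore maintain no permanent structure. A node of level $k+1$ is a *processor*: a thin slanted segment of space-time, launched by a rare noise pattern called a *beacon*, with a fixed lifetime. Segments of opposite slopes exchange messages where they cross, and each takes threshold votes on what it hears. A *guard* confines corrupted processors to thin segments too, so a fault casts few votes. Each level copies one bit from the level above. At time $t$, the levels of scale much larger than $t$ still hold the initial value.

## 2. Setting

Let $U(x,t)$, $(x,t)\in\mathbb Z^2$, be independent and uniform on $[0,1]$. For $t\ge1$, set $\xi_t(x)=1$ iff $U(x,t)\le\varphi(\xi_{t-1}(x+\cdot))$.

### Scales

Fix integers $c$ and $r$ with $(1-\varepsilon/2)^c\le2^{-10^4}$ and $r\ge\max\{1000,\,c\log_2(2/\varepsilon)\}$. Put
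$$\gamma=\frac1{800r},\qquad \zeta_k=\frac{\gamma\,2^{-k/r}}{10r},\qquad\text{so that }\sum_{k\ge0}\zeta_k\le\gamma/5 .$$
Then choose, in this order, a large integer $m_0$, a small $\eta>0$ and a large integer $A$. Constants $C$ do not depend on $A$, $k$ or $m$.

For $k=ir+j$ with $i\ge0$ and $0\le j<r$, put $a_k=A2^i(r+j)$ and
$$n_k=2^{a_k},\quad Q_k=n_k^{200},\quad T_k=128Q_k,\quad W_k=2T_k,\quad \delta_k=n_k^{-12},$$
$$\ell_k=400(a_k+\dots+a_{k+r-1})-50a_k .$$
Let
$$X_0=2^{\ell_0}n_0^{50},\quad Y_0=1,\quad X_{k+1}=Q_kX_k,\quad Y_{k+1}=64Q_kY_k,\quad \Lambda_k=X_kY_k .$$
Let $M_0=M_1=m_0$, and $M_{k+1}=M_k+r$ for $k\ge1$. Then $64^k\le n_k<n_{k+1}\le n_k^{1.001}$, and

$$\ell_{k+r}=2\ell_k,\qquad 399ra_k\le\ell_k\le a_k/\gamma,\qquad \Lambda_k=64^kn_k^{50}2^{\ell_k},\tag{1}$$
$$\Lambda_{k+1}^2\exp(-n_k)\le2^{-3\ell_m}\qquad(m\le M_{k+1}),\tag{2}$$
$$\Lambda_k^2\le2^{\zeta_k\ell_m}\le n_m\qquad(k\ge1,\ m>M_k).\tag{3}$$

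Inequality (2) holds for large $A$ because $\ell_m\le CA2^k\le Ca_k^r$. Inequality (3) holds for large $m_0$, uniformly in $A$, because $\log_2\Lambda_k\le2\ell_k$ and $\ell_m/\ell_k\ge2^{(m-k)/r-1}$.

When working at level $k$ we drop the index $k$, and a prime refers to level $k+1$. Points are always points of the original lattice, but **space is measured in units of $X_k$ and time in units of $Y_k$**. A half-open unit square thus contains $\Lambda$ points. Distances are in the supremum norm.

The *window* is $\{|x|\le12,\ \frac12<t<2\}$. A point $u$ is a *parent* of $v$ if $v-u$ is in the window. The *tile* with corner $z$ is the set of points of $z+[0,\delta)^2$. Let $K$ be the tile with corner $(0,\delta)$ if $k\ge1$, and with corner $(0,0)$ if $k=0$.

### Registers and codes

A *register* is a subset of $\{0,\dots,W-1\}^2$. A *circuit* has three kinds of gates: union, intersection, and shift $S\mapsto S+h$ by a fixed $h\in\mathbb Z^2$. A shift discards the elements that leave the square. Circuits are monotone for inclusion, which we write $\le$.

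We write $0$ and $\top$ for the empty and full register, or tuple of registers. Bits are stored as $0$ or $\top$. The function $\operatorname{any}(\cdot)$ of a tuple is $0$ if the tuple is $0$, and $\top$ otherwise. It is computed by taking a union and then applying $O(\log W)$ doubling steps $S\leftarrow S\cup(S+h)$.

The *code* $\langle p\rangle$ of a lattice vector with $|p|\le2W$ lists the binary digits of its unscaled coordinates, each followed by its complement. It occupies a block of $O(a_k)$ registers and is never $0$. Put
$$\beta_z(v)=\langle v-z\rangle\ \text{ if }v-z\in K,\qquad \beta_z(v)=0\ \text{ otherwise}.$$

A *field* $s$ assigns a block of code length to each point. A point $z$ is a *witness* for $s$ on a set $G$ if $s\le\beta_z$ on $G$. The field is *clean* on $G$ if it has a witness there. It is *silent* on $G$ if it vanishes there, in which case every point is a witness.

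### Upper and lower evolutions

A level-$k$ *word* is a tuple of registers in two parts. The *beacon part* has a block $s_m$ for each *input type* $m$ with $k<m\le M_k$. The *working part* is described in Section 3 and includes a register $\mu$. The *rule* $b=b_k$ is a circuit that maps a code and a word to a working part.

A level-$k$ *environment* consists of a set of *upper faults*, a set of *lower faults*, and, for each input type, a field $\bar s_m$ and a set of points $B_m$. It determines two evolutions.

**Upper evolution.** At times $t\le0$, put $\overline w(v)=0$. At positive times, put $\overline w(v)=\top$ at upper faults. Elsewhere its beacon blocks are $\bar s_m(v)$ and its working part is
$$\bigcup_{u\text{ parent of }v}b(\langle v-u\rangle,\overline w(u)).$$

**Lower evolution.** At times $t\le0$, put $\underline w(v)=\top$. At positive times, put $\underline w(v)=0$ at lower faults. Elsewhere its beacon blocks are $\bigcup_{z\in B_m}\beta_z(v)$ and its working part is
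$$\bigcup_{\text{tiles }G\text{ of parents of }v}\ \ \bigcap_{u\in G}b(\langle v-u\rangle,\underline w(u)).$$

## 3. The rules

We first describe $b_k$ in terms of $b'=b_{k+1}$, assuming that $b'$ has at most $n'^3$ gates and inputs. Lemma 1 removes the infinite regress.

### A network that evaluates $b'$ and counts votes

Let $\kappa=W'/W$. Split a level-$(k+1)$ register $S$ into the $\kappa^2\le n^{0.4}$ level-$k$ registers
$$\{y:\kappa y+\rho\in S\},\qquad\rho\in\{0,\dots,\kappa-1\}^2,$$
called its *pieces*. Unions and intersections act piece by piece, and each piece of $S+h$ is a shift of one piece of $S$. So $b'$ becomes a level-$k$ circuit with at most $n^4$ gates and inputs.

In a *network*, each register has two *slots*, and its value is their intersection. A *wire* leads from a register to a slot and carries a shift. In one step, each slot is overwritten by the union of the shifted values on its incoming wires and any external input.

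Put $H=2n^4$ and $\theta=n^6$. The network $\mathcal N$ has the following registers, fewer than $n^{11}$ in all.

- A *port* $I$, with no incoming wires, for each piece of the input of $b'$.
- For each port, a chain $J_1\leftarrow I$ and $J_h\leftarrow J_{h-1}\cup I$ for $2\le h\le H$. Thus $J_H$ is the union of the last $H$ values of $I$.
- A copy of $b'$, with one register per gate, fed by the registers $J_H$. Call its output $O=(O_i)$.
- For each $O_i$, a counter $N_1\leftarrow N_1\cup O_i$ and $N_h\leftarrow(N_h\cup N_{h-1})\cap(N_h\cup O_i)$ for $2\le h\le\theta$.
- A *latch* $L\leftarrow L$ for each piece of a level-$(k+1)$ beacon part.

Only ports and latches receive external input. The registers $N_\theta$ and the latches are the *result registers*. Together they form a level-$(k+1)$ word. Since the copy of $b'$ is monotone and has depth at most $n^4$, we have:

**(N1)** If the network starts from $0$ and the ports are $\le y$ at all steps in $[j-2H,j)$, then $O\le b'(y)$ at step $j$.

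**(N2)** If each port contains its part of $y$ at some step within $10$ of $j$, then $O\ge b'(y)$ at step $j+H-10$.

**(N3)** Result registers never decrease. The register $N_\theta$ contains each element that was in $O_i$ at $\theta$ earlier steps. If the network starts from $0$, it contains no others.

### Tracks

Types $m$ with $M_k<m\le M_{k+1}$ are *derived*. For each, the working part has a block $d_m$, and we write $s_m=s_{m-r}\cap d_m$. Besides these blocks and $\mu$, the working part consists of *tracks*.

Each track has a *guard* register $g$ and an *address* block $\alpha$. Its *masked address* $\hat\alpha$ is obtained by intersecting each register of $\alpha$ with $\operatorname{any}(g)$. Each track is also assigned a *trigger* and a *shape*.

- There is a *flood track* for each $m$ with $k+2\le m\le M_{k+1}$. Its trigger is $s_m$ and its shape is $\Sigma_0=\{|x|\le t,\ 1\le t\le Q/n\}$.
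- There is a *processor track* for each $\sigma=\pm1$. Its trigger is $s_{k+1}$. With $\lambda_\sigma(x,t)=x-\sigma t$, its shape is $\Sigma_\sigma=\{0\le\lambda_\sigma<8,\ 1\le t<W\}$. It also has two slot registers, whose intersection is denoted $\mathrm{val}_\sigma$.

*Row* $j$ of a shape is its part with $j\le t<j+1$. *Column* $i$ of $\Sigma_\sigma$ is its part with $8in^{-11}\le\lambda_\sigma<8(i+1)n^{-11}$. Their intersection, a *cell*, will hold register $i$ of $\mathcal N$ at step $j$. The following facts are immediate.

**(G)** In each shape, $K$ consists of parents of every point of row 1, and every point of row $j+1$ has a tile of parents in row $j$. Each cell of $\Sigma_\sigma$ contains a *bottom tile*, meaning one whose corner has integer time. A bottom tile in $\Sigma_\sigma$ consists of parents of every point of the next row.

### Clauses

The output of $b(\langle\Delta\rangle,w)$ is the union of what the following clauses write. They read the parent's word $w$.

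1. **Delay.** If $m$ is derived, $s_{m-r}=\langle p\rangle$ and $q=p+\Delta-(0,1)\in K$, write $\langle q\rangle$ to $d_m$.
2. **Guards.** Write $\operatorname{any}(\text{trigger})$ to $g$. On a flood track also write $g+(0,n)$. On processor track $\sigma$ also write $g+(\lfloor W\lambda_\sigma(\Delta)/8\rfloor+i,\,1)$ for $i=0,1$.
3. **Addresses.** If $\hat\alpha=\langle p\rangle$ and $p+\Delta$ is in the track's shape, write $\langle p+\Delta\rangle$ to $\alpha$. A separate clause does the same with the trigger in place of $\hat\alpha$.
4. **Wires.** Suppose $\hat\alpha_\sigma=\langle p\rangle$, with $p$ in column $i$ of $\Sigma_\sigma$ and $p+\Delta$ in column $i_1$ of the next row. For each wire from register $i$ to a slot of register $i_1$, write $\mathrm{val}_\sigma$, shifted as the wire prescribes, to that slot.
5. **Listening.** *Precondition:* $\hat\alpha_\sigma=\langle p\rangle$, with $p\in\Sigma_\sigma$ and $p+\Delta$ in the next row, in the column of a port. *Action:* suppose $\hat\alpha_{-\sigma}=\langle q\rangle$ and $\Delta'=q-p+(2\sigma T,0)$ is in the level-$(k+1)$ window. If the port is for a piece of the displacement code, write that piece of $\langle\Delta'\rangle'$ to both slots of track $\sigma$. If it is for a piece of the word, and $q$ is in the column of the result register for the same piece, write $\mathrm{val}_{-\sigma}$ to both slots.
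6. **Reading beacons.** *Precondition:* $\hat\alpha_\sigma=\langle p\rangle$, with $p$ in row $T-1$ and $p+\Delta$ in row $T$, in the column of a latch for $s'_m$. *Action:* if flood track $m$ has masked address $\langle q\rangle$ and $o=q-p+(\sigma T,T)\in K'$, write the latch's piece of $\langle o\rangle'$ to both slots of track $\sigma$.
7. **Memory.** Write $\mu+(0,n)$ to $\mu$. In a separate clause, if $\hat\alpha_\sigma=\langle p\rangle$ with $p$ in row $T$, in the column of a result register for a piece of $\mu'$, write $\operatorname{any}(\mathrm{val}_\sigma)$ to $\mu$.

On blocks that are not genuine codes we require monotonicity and two further properties.

**(I1)** A clause writes $0$ if a block that it decodes is $0$.

**(I2)** The output of clauses 5 and 6 is intersected with a separately computed bit for the precondition. That bit depends only on $\langle\Delta\rangle$ and $\hat\alpha_\sigma$.

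**Lemma 1.** *For large $A$ there are circuits $b_k$, $k\ge0$, with at most $n_k^3$ gates and inputs, that satisfy these specifications simultaneously.*

*Proof.* Each test above, each bit of a written code, and each binary digit of a shift is a Boolean function of at most three encoded vectors. Call these the *control bits*. There are $a_k^{O(1)}$ of them, and given them the clauses need $a_k^{O(1)}$ further gates. Indeed, a conditional write is an intersection. A variable shift is a sequence of steps
$$S\leftarrow(\chi\cap(S+h))\cup(\bar\chi\cap S),$$
where $\chi,\bar\chi$ are complementary control bits and $h$ is $(\pm2^i,0)$ or $(0,\pm2^i)$. Only one sign is activated in each coordinate.

Fix a universal Turing machine with polynomial overhead. For an *arbitrary* program text $e$, define $b_k[e]$ as follows. Compute each control bit by the standard tableau circuit, of size $O(n_k^2)$, for $n_k$ steps of the universal machine running $e$ on the input
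$$(e,\ A,\ k,\ \text{name of the bit},\ \text{arguments}).$$
Carry each wire together with its negation, so that only unions and intersections are needed. The constants $0$ and $\top$ are available as $S+(W,0)$ and $\operatorname{any}(\langle\Delta\rangle)$. Intersect each control bit with $\operatorname{any}$ of each of its arguments, which gives (I1), and wire in (I2). For fixed $e$ and large $A$, the size bound holds for all $k$.

Tableau circuits are regular. Hence the type, inputs and shift of a given gate of $b_{k+1}[e]$ can be found in time polynomial in $|e|+a_k$, *without running $e$*. The same holds for the wires between two given registers of the network built from $b_{k+1}[e]$. So a single algorithm, which takes $e$ as part of its input, evaluates the intended control bits for that network in time polynomial in $|e|+a_k$.

Let $e$ be the text of this algorithm. It does not depend on $A$. For large $A$ its running time on the universal machine is less than $n_k=2^{a_k}$ for every $k$. Take $b_k=b_k[e]$. ∎

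## 4. Each level simulates the next

This section is deterministic. Fix a level-$k$ environment. Empty intersections equal $\top$.

For a derived type $m$, define
$$\bar s_m(v)=\bar s_{m-r}(v)\cap\bigcap_z\beta_{z+(0,1)}(v),\qquad B_m=\{z\in B_{m-r}:z-(0,1)\in B_{m-r}\}.$$
The intersection is over the witnesses $z$ for $\bar s_{m-r}$ on the set of parents of $v$. By clause 1, the following holds for derived types as well as input types.

**(B)** If neither $v$ nor any parent of $v$ is an upper fault, then $s_m\le\bar s_m(v)$ in $\overline w(v)$. If $z\in B_m$ has no lower fault within distance 2, then $s_m\ge\beta_z(v)$ in $\underline w(v)$ for all $v$.

Define the symmetric convex sets
$$D_0=\{|x|,|t|\le20W/n\},\qquad D_\sigma=\{|\lambda_\sigma|\le30,\ |t|\le2W\},$$
$$E_\sigma=\{|\lambda_\sigma|\le5H,\ |t|\le30W\}.$$
Each $D$ contains $K$, the window and the corresponding shape. Translates of $E_\sigma$ are called *bands*. A set is *$m$-good* if it contains no upper fault and $\bar s_m$ is clean on it.

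A *processor* is a pair $(z,\sigma)$. Its rows and columns are those of $z+\Sigma_\sigma$, and its *midpoint* is $z+(\sigma T,T)$.

- It is *isolated* if $z+10D_\sigma$ is $(k+1)$-good with witness $z$.
- It is *complete* if $z\in B_{k+1}$ and $z+D_\sigma$ contains no lower fault.
- Its row $j$ is *bad* if the band $z+(\sigma j,j)+E_{-\sigma}$ is not $(k+1)$-good.

A level-$(k+1)$ tile is *rich* if, for each $\sigma$, it contains the midpoints of $\theta$ complete processors of sign $\sigma$ whose values of $\lambda_\sigma$ differ pairwise by at least 2.

**The level-$(k+1)$ environment** is defined as follows.

- $v$ is an upper fault if one of the two processors with midpoint $v$ has at least $\theta$ bad rows.
- $v$ is a lower fault if some level-$(k+1)$ tile of its level-$(k+1)$ parents is not rich.
- $\bar s'_m(v)=\top$ if $v+10D_0$ contains a level-$k$ upper fault. Otherwise $\bar s'_m(v)=\bigcap_z\beta'_z(v)$, over the witnesses $z$ for $\bar s_m$ on $v+10D_0$.
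- $B'_m=\{z\in B_m: z+D_0\text{ contains no level-}k\text{ lower fault}\}$.

**Lemma 2 (confinement).** *Consider a track with trigger $s_m$, shape $\Sigma$ and corresponding set $D$, in the upper evolution. Suppose $y+10D$ is $m$-good with witness $z$. If $u\in y+2D$ and $\hat\alpha(u)\ne0$, then $u-z\in\Sigma$, $\hat\alpha(u)\le\langle u-z\rangle$, and $z+K$ contains a point of positive time.*

*Proof.* Call a point *alive* if its guard is nonempty. Call it a *source* if it is an upper fault or has nonzero trigger.

Trace an element of a guard backwards through clause 2. On a flood track its second coordinate drops by $n$ at each step, so we reach a source within $W/n$ steps. On a processor track there are fewer than $W$ shifting steps, followed by at most one step to a source. The first coordinates of the shifts have a sum of absolute value less than $W$, and each is within 1 of $W\lambda_\sigma(\Delta)/8$. So the shifting steps change $\lambda_\sigma$ by less than 16 in total, and the last step changes it by at most 14. In both cases, every alive point $u$ has a source in $u+D$.

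By (B), all sources in $y+8D$ lie in $z+K$, and they have positive time. Hence all alive points of $y+7D$ lie in $z+2D$.

Now suppose $u\in y+2D$ is alive. Then $z\in y+4D$. The set $Z$ of alive points of $z+2D$ therefore lies in $y+6D$, contains $u$, and contains every alive parent of each of its members. The triggers at parents of its members are at most $\beta_z$. The conclusion follows on $Z$ by induction on time, using clause 3, monotonicity and (I1). ∎

**Lemma 3 (upper simulation).** *Let $(z,\sigma)$ be isolated, with midpoint $v$. In the upper evolution, at each of its points in the column of a result register, $\mathrm{val}_\sigma$ is contained in the corresponding piece of $\overline w'(v)$.*

*Proof.* We use induction on the time of the point, for all isolated processors at once. At times $\le0$ the claim is trivial.

Apply Lemma 2 with $y=z$. At each parent $u$ of a point of $z+\Sigma_\sigma$, either $\hat\alpha_\sigma(u)=0$, or $u\in z+\Sigma_\sigma$ and $\hat\alpha_\sigma(u)\le\langle u-z\rangle$. If $v$ has time $\le0$, the first case always holds, so all slots are $0$. If $v$ has positive time and is a level-$(k+1)$ upper fault, there is nothing to prove.

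In the remaining case, the values in the cells are bounded above by a run of $\mathcal N$ that starts from $0$ in row 1. Its external inputs are the unions of what clauses 5 and 6 write into each cell. By (I2) these inputs reach only ports and latches, whatever the other tracks contain.

The latches are written from row $T-1$, which is within distance 10 of $v$. If $v+10D_0$ is $m$-good with witness $z_1$, then Lemma 2 and clause 6 bound the latches for $s'_m$ by $\beta'_{z_1}(v)$. So they are bounded by $\bar s'_m(v)$.

Let $j$ be an earlier row that is not bad, and let $z_1$ be a witness for its band. The ports in rows $[j-2H,j)$ are written from points $u$ for which $u+11D_{-\sigma}$ lies in this band. If $\hat\alpha_{-\sigma}(u)\ne0$ at such a point, Lemma 2 gives $u\in z_1+\Sigma_{-\sigma}$ and $\hat\alpha_{-\sigma}(u)\le\langle u-z_1\rangle$. It follows that $(z_1,-\sigma)$ is isolated.

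Let $v_1$ be the midpoint of $(z_1,-\sigma)$. On the genuine codes, clause 5 has $\Delta'=v-v_1$. So either these ports are all $0$, or $v_1$ is a level-$(k+1)$ parent of $v$ and, by induction, they are bounded by $(\langle v-v_1\rangle',\overline w'(v_1))$. By (N1), $O$ in row $j$ is then bounded by the working part of $\overline w'(v)$.

An element outside that working part can thus occur in $O$ only in bad rows. There are fewer than $\theta$ of them, and (N3) finishes the proof. ∎

**Lemma 4 (lower simulation).** *Let $(z,\sigma)$ be complete, with midpoint $v$. In the lower evolution, $\hat\alpha_\sigma(u)\ge\langle u-z\rangle$ on $z+\Sigma_\sigma$. In rows $j\ge T$, throughout the column of each result register, $\mathrm{val}_\sigma$ contains the corresponding piece of $\underline w'(v)$.*

*Proof.* Use (B), (G) and induction on $j$. A point $u$ of row $j$ has address at least $\langle u-z\rangle$, and its guard contains $(\lfloor W\lambda_\sigma(u-z)/8\rfloor,\,j-1)$. The two shifts in clause 2 cover the two possible carries when floors are added. This proves the first claim. The same argument, with guard element $(0,n(j-1))$, shows:

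(∗) If $z_1\in B'_m$, then flood track $m$ has $\hat\alpha(u)\ge\langle u-z_1\rangle$ on $z_1+\Sigma_0$.

By clause 4 and (G), the intersections of the values over the cells dominate a run of $\mathcal N$. Anything that all points of a bottom tile write by clause 5 or 6 may be used as external input.

If $v$ has time $\le0$, then row $T-1$ is all $\top$ and (N3) applies. For positive times we use induction on the time of $v$. We may assume that $v$ is not a level-$(k+1)$ lower fault.

*Beacon part.* Let $z_1\in B'_m$ and $v-z_1\in K'$. In level-$k$ units,
$$K'=[0,\delta'Q)\times[64\delta'Q,128\delta'Q),\qquad n^{187}\le\delta'Q\le Q/n^{12}.$$
So row $T-1$ lies in $z_1+\Sigma_0$. By (∗), clause 6 writes $\beta'_{z_1}(v)$ to the latches.

*Working part.* Take an element of the working part of $\underline w'(v)$. It belongs to $b'(\langle v-v_1\rangle',\underline w'(v_1))$ for all $v_1$ in some level-$(k+1)$ tile of parents. That tile is rich. Let $v_1$ be one of its $\theta$ midpoints of complete processors of sign $-\sigma$, and write $v-v_1=(\Delta_x,\Delta_t)$. Then $|\Delta_x|\le12Q$ and $32Q<\Delta_t<128Q$, so
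$$\tfrac12(\Delta_t\pm\Delta_x)\in(10Q,70Q).$$

The lines $\lambda_\sigma(\cdot-v)=h$ and $\lambda_{-\sigma}(\cdot-v_1)=h_1$ meet at time
$$-\tfrac12(\Delta_t+\sigma\Delta_x)+\tfrac\sigma2(h_1-h)$$
relative to $v$. Let $h_1$ be the middle of any column, choose $h\in[2,4]$ to make this time an integer, and round the space coordinate to the lattice. We obtain a bottom tile of $(z,\sigma)$ in a row within 4 of
$$j(v_1)=\lfloor T-\tfrac12(\Delta_t+\sigma\Delta_x)\rfloor\in[T-70Q,\,T-10Q].$$
This tile lies inside the chosen column of the other processor, between that processor's rows $T$ and $W-1$.

By induction and clause 5, every port receives its part of $(\langle v-v_1\rangle',\underline w'(v_1))$ within 5 rows of $j(v_1)$. By (N2), our element is in $O$ in row $j(v_1)+H-10<T-1$. The $\theta$ numbers $j(v_1)$ are distinct, because the values $\lambda_{-\sigma}(v_1)$ differ by at least 2. Now apply (N3). ∎

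## 5. The function $f$ and the bottom level

In this section $n=n_0$ and coordinates are unscaled. At level 0, the parents of $(x,t)$ are the points $(y,t-1)$ with $|x-y|\le12X_0$. Tiles are horizontal intervals of $\delta_0X_0\ge n^{399r}$ sites.

View a level-0 word as a string of at most $n^{401}$ bits. The greedy algorithm gives a Sidon set $S\subset[1,n^{1209}]$ of size $n^{403}$. Distinct translates of $S$ share at most one site. Choose disjoint sets $S_i\subset S$ of size $n^2$, one for each bit $i$ of a word.

For $1\le m\le m_0$, let $\nu_m=\lceil\ell_m/\log_2(1/\varepsilon)\rceil$. Let $\Pi_m$ consist of the first $\nu_m$ elements of $S$, each multiplied by $n^{1300}$.

Given a configuration $\xi$, make the following definitions.

- There is a *marker* at $x$ if $\xi=1$ on $x+[0,ca_0)$.
- The word $R(x)$ has bit $i$ equal to 1 iff $\xi=1$ on more than half of $x+S_i$.
- The word $V(x)$ has working part $\bigcup_{|x-y|\le12X_0}b_0(\langle(x-y,1)\rangle,R(y))$. Its block $s_m$ is the union of the codes $\langle(x-y,0)\rangle$ over all $y$ with $0\le x-y<\delta_0X_0$ and $\xi=1$ on $y+\Pi_m$.

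**Definition.** $f(\xi(y+\cdot))=1$ iff $y\in x+S_i$ for some marker $x$ and some $i$ with $V(x)_i=1$. The event $\mathcal E$ is that the register $\mu$ of $V(0)$ is nonempty.

Each operation is local, monotone and translation-equivariant, so $f$ is a monotone local function.

We now define the level-0 environment. We may assume $\eta\le\varepsilon/2$ and $\varepsilon+3\eta<\frac12$.

- $(x,t)$ is a *candidate* if $U(\cdot,t-1)\le1-\varepsilon/2$ on $x+[0,ca_0)$.
- $(y,t)$ is *possible* if $U(y,t)\le\varepsilon+\eta$, or if $y\in x+S$ for some candidate $(x,t)$. It is *sure* if $U(y,t)\le\varepsilon-\eta$.
- $\bar s_m$ is the union of the $\beta_{(x,t)}$ for which all sites of $x+\Pi_m$ are possible at time $t-1$. The set $B_m$ consists of the $(x,t)$ for which they are all sure.
- $(x,t)$ is an upper fault if there are more than $\eta n^2$ candidates $(y,t)$ with $|x-y|\le n^{1209}$. It is also an upper fault if, for some $i$, more than $(\varepsilon+2\eta)n^2$ sites $y\in x+S_i$ have $U(y,t)\le\varepsilon+\eta$.
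- $(x,t)$ is *reliable* if all of $x+[0,ca_0)$ is sure at time $t-1$ and, for every $i$, more than half of the sites $y\in x+S_i$ have $U(y,t)\le1-\varepsilon-\eta$. A point is a lower fault if some tile of its parents contains no reliable point.

Let $R_t$ be $R$ computed from $\xi_t$, and let $V_t$ be $V$ computed from $\xi_{t-1}$.

**Lemma 5.** *Let $t\ge1$. From the start $\mathbf 0$ we have $V_t(x)\le\overline w_0(x,t)$. From the start $\mathbf 1$ we have $V_t(x)\ge\underline w_0(x,t)$.*

*Proof.* From the start $\mathbf 0$, a marker of $\xi_{t-1}$ at $x$ makes $(x,t)$ a candidate, and every site holding a 1 is possible. Suppose $(x,t)$ is not an upper fault and $V_t(x)_i=0$. Only markers other than $x$ can make $f=1$ on $x+S_i$, and each does so on at most one site. So $\xi_t$ has at most $(\varepsilon+3\eta)n^2$ ones there. Hence $R_t\le V_t$ away from upper faults. Since $R_0=0$, induction on $t$ gives $R_t,V_t\le\overline w_0(\cdot,t)$.

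From the start $\mathbf 1$, every sure site with $t\ge0$ holds a 1, and $R_0=\top$. At reliable points with $t\ge1$ we have $R_t\ge V_t$. Every tile of parents of a point that is not a lower fault contains a reliable point. The second claim follows by induction on $t$. ∎

## 6. Probability estimates

Sections 4 and 5 define the environments at all levels as translation-equivariant functions of $U$. Induction on $k$ gives the following, in level-$k$ units.

**(L)** The faults, fields and sets $B_m$ at a point are determined by $U$ within distance $10^4$. For $k\ge1$ and input types $m$, distance $1/100$ suffices for $\bar s_m$ and $B_m$.

Indeed, level-$(k+1)$ faults are determined within $32W<10^4Q$ level-$k$ units, and $\bar s'_m$ and $B'_m$ within $CQ/n$.

A *box* is a square of side $10^5$. A random field is *$\pi$-sparse* if, on each box, it is not silent with probability at most $\pi$, and not clean with probability at most $\pi^{5/4}$. For such a field satisfying (L), and a set $G$ covered by $N$ unit squares,
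$$\mathbb P(\text{not silent on }G)\le N\pi,\qquad \mathbb P(\text{not clean on }G)\le N\pi^{5/4}+(N\pi)^2.\tag{4}$$
For the second bound there are two cases. If the support in $G$ has two points more than $3\cdot10^4$ apart, then two independent unit squares are not silent. Otherwise that support lies in the box centred at one of the squares.

Put
$$\gamma_k=\frac\gamma2+2\sum_{j<k}\zeta_j\le\gamma,\qquad \pi_{k,m}=\Lambda_k2^{-(1-\gamma_k)\ell_m}.$$
By (1), for $m>k$,
$$\pi_{k,m}\le\Lambda_{m-1}n_m2^{-\ell_m}\le n_m^{52}/Q_{m-1}^2\le n_{m-1}^{-347}.\tag{5}$$

**Proposition 6.** *At every level $k$ the following hold.*

(a) *A given point is an upper fault with probability at most $\exp(-n)$, and likewise a lower fault.*

(b) *For each input type $m$, the field $\bar s_m$ is $\pi_{k,m}$-sparse.*

(c) *For each input type $m$, $\mathbb P(z\in B_m)\ge2\cdot2^{-(1+\gamma)\ell_m}$. Any set of $n_m^32^{\ell_m}$ points meets $B_m$ with probability at least $\frac34$.*

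(d) *A given band fails to be $(k+1)$-good with probability at most $n^{-227}$. A given level-$(k+1)$ tile fails to be rich with probability at most $2\exp(-n^7/4)$.*

*Proof.* **Step 1: (a) and (b) at level 0.** A point is a candidate with probability at most $n^{-10^4}$. Among $\eta n^2$ candidates, at least $\eta n^2/(ca_0)$ use disjoint variables. So the first kind of upper fault has probability at most
$$\big(3n^{1209}n^{-10^4}\big)^{\eta n^2/(ca_0)}.$$
By Hoeffding's inequality, each of the counting conditions on a set $x+S_i$ fails with probability at most $\exp(-n^2/C)$. A run of $ca_0$ sites is sure with probability at least $n^{-r}$, and a tile has room for more than $n^{398r}$ disjoint runs. Union bounds give (a).

Two distinct space-time translates of $\Pi_m$ contain at least $2\nu_m-1$ sites between them. Because of the spacing $n^{1300}$, these sites fall into groups of size at most two, and the events of being possible are independent across groups. One site is possible with probability at most $\varepsilon+\eta+n^{-9000}$. Two distinct sites are both possible with probability at most $(\varepsilon+\eta)^2+2n^{-9000}$.

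So one translate is entirely possible with probability at most $(\varepsilon+2\eta)^{\nu_m}$, and two are with probability at most $(\varepsilon+2\eta)^{2\nu_m-1}$. For small $\eta$ we have $(\varepsilon+2\eta)^{\nu_m}\le2^{-(1-\gamma/4)\ell_m}$. At most $C\Lambda_0$ translates affect a box. Hence $\bar s_m$ is not silent on it with probability at most $\pi_{0,m}$, and not clean with probability at most $\pi_{0,m}^2/\varepsilon\le\pi_{0,m}^{5/4}$.

Now assume the proposition below level $k$, and (a) and (b) at level $k$.

**Step 2: (c) at level $k$.** Let $B_m^\circ$ be the set of type $m$ at the level where it is first defined. We have
$$\mathbb P(z\in B_m^\circ)\ge4\cdot2^{-(1+\gamma)\ell_m}.$$
For $m\le m_0$ the probability is $(\varepsilon-\eta)^{\nu_m}$, so this holds for small $\eta$ and large $A$. For a derived type it follows by squaring the bound (c) for type $m-r$, since the two defining events are independent by (L).

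By (a) and (2), the probability that $z$ has been removed from the set by level $k$ is at most $\sum_j\Lambda_{j+1}\exp(-n_j)\le2^{-3\ell_m}$. The sum is over $j<k$ with $m\le M_{j+1}$. This proves the first claim.

The variables determining $\{z\in B_m^\circ\}$ overlap those of fewer than $n_m$ other points. The number is at most $\nu_m^2$ if $m\le m_0$. It is at most $C\Lambda_j$ for a type derived at level $j$, and then (3) applies. So the given set contains $n_m^22^{\ell_m}$ points with independent events, each of probability at least $2^{-\ell_m}/n_m$. It misses $B_m$ with probability at most $\exp(-n_m)+n_m^22^{-2\ell_m}\le\frac14$.

**Step 3: (d) at level $k$.** A band is covered by $CHW\le n^{205}$ unit squares. By (a), (4) and (5), it fails to be good with probability at most
$$n^{205}\Lambda\exp(-n)+n^{-228}+n^{-284}\le n^{-227}.$$

A level-$(k+1)$ tile has width $\delta'Q$. Along its bottom edge place $n^7$ squares of side $L=\delta'Q/n^8\ge n^{179}$, with spacing $nL$. By (1), each contains $\Lambda L^2\ge n'^32^{\ell_{k+1}}$ points.

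Fix $\sigma$. By (c), each square contains a point of $B_{k+1}+(\sigma T,T)$ with probability at least $\frac34$. A lower fault within distance $4W$ of the square has probability at most $C\Lambda'\exp(-n)\le\frac14$. So each square contains the midpoint of a complete processor of sign $\sigma$ with probability at least $\frac12$.

These $n^7$ events are independent by (L), since they depend on well-separated strips parallel to $(\sigma,1)$. By Hoeffding's inequality, fewer than $n^6$ of them occur with probability at most $\exp(-n^7/4)$.

**Step 4: (a) at level $k+1$.** For lower faults, take a union bound over $C\Lambda'$ tiles.

For upper faults, note that by (L) rows that are pairwise at least $6H$ apart are bad independently. Any $\theta$ bad rows include at least $n^2/12$ such rows. The probability of an upper fault is therefore at most
$$2(Wn^{-227})^{n^2/12}\le\exp(-n').$$

**Step 5: (b) at level $k+1$.** First let $m$ be derived at level $k$, so that $k\ge1$. Write $s=\bar s_{m-r}$ and $\pi=\pi_{k,m-r}$. Let $G$ be a box and $G^+$ its enlargement by 12. By (4), $s$ is not silent on $G^+$ with probability at most $C\pi$, and not clean there with probability at most $C\pi^{5/4}$. Cut $G^+$ into boundedly many time slabs of height $1/100$. By (L), parts of $G^+$ separated in time by $1/10$ are independent.

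If $\bar s_m(v)\ne0$, then $s$ is nonzero both at $v$ and at a parent of $v$, which is earlier by more than $\frac12$. So $\bar s_m$ is not silent on $G$ with probability at most $C\pi^2$.

If $\bar s_m$ is not clean on $G$, let $Z$ be its support in $G$. There are two cases.

- The times of $Z$ span more than $\frac14$. Then $s$ is nonzero at three points of $G^+$ with time gaps greater than $\frac14$. This has probability at most $C\pi^3$.
- They span at most $\frac14$. The field $s$ is clean neither on $Z$ nor on the set of parents of $Z$, since either witness would give one for $\bar s_m$. These two sets are separated in time by at least $\frac14$. A union bound over the position of the gap gives probability at most $C\pi^{5/2}$.

Thus $\bar s_m$ is $C\pi^2$-sparse. Since $\pi^2=\Lambda\pi_{k,m}$, inequality (3) shows that it is $\tilde\pi$-sparse, where $\tilde\pi=2^{\zeta_k\ell_m}\pi_{k,m}$. The same is trivially true for input types.

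Now let $m$ be any input type of level $k+1$. A level-$(k+1)$ box enlarged by $10D_0$ is covered by $N=CQ^2$ level-$k$ unit squares. By (2), it contains a level-$k$ upper fault with probability at most $N\tilde\pi^{5/4}$. If it contains none, and $\bar s_m$ is silent or clean on it, then $\bar s'_m$ is respectively silent or clean on the box. By (4), the two failure probabilities are at most
$$2N\tilde\pi\qquad\text{and}\qquad2N\tilde\pi^{5/4}+(N\tilde\pi)^2 .$$
Since $\zeta_k\ell_m\ge A/C$, we have $2N\tilde\pi\le\pi_{k+1,m}<1$. The second bound is then at most $(2N\tilde\pi)^{5/4}$. This completes the induction. ∎

## 7. Proof of the theorem

Fix a lattice point $v_0=(0,t)$ with $t\ge1$. Let $\Omega_k$ be the event that all of the following hold at level $k$.

- For each $\sigma$ and each $u$ within distance $Q$ of $v_0$, the set $u+11D_\sigma$ is $(k+1)$-good.
- There is no lower fault within distance $Q$ of $v_0$.
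- Every level-$(k+1)$ tile whose corner is within level-$(k+1)$ distance 1 of $v_0$ is rich.

Each set in the first condition lies in one of $CQ$ fixed bands. By Proposition 6, $\mathbb P(\Omega_k^c)\le1/n_k$. So for large $A$ all the $\Omega_k$ hold together with probability at least $\frac34$. We show that on this event $\mu$ is empty in $\overline w_0(v_0)$ and nonempty in $\underline w_0(v_0)$.

**Upper evolution.** Suppose $\mu\ne0$ in $\overline w_k(v_k)$, where $v_k$ is within level-$k$ distance 1 of $v_0$ and is not later than $v_0$. Trace an element of $\mu$ backwards, as for a flood guard. There is no upper fault nearby, so we reach an earlier point $u\in v_k+D_0$ at which the second part of clause 7 has nonzero output, for some $\sigma$.

By Lemma 2, $u$ lies in an isolated processor $(z,\sigma)$, with $\hat\alpha_\sigma(u)\le\langle u-z\rangle$, and $z$ has time greater than $-1$. By monotonicity of the clause, $u$ is in row $T$, in a result column for $\mu'$, and $\mathrm{val}_\sigma(u)\ne0$.

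Let $v_{k+1}$ be the midpoint of this processor. By Lemma 3, $\mu\ne0$ in $\overline w_{k+1}(v_{k+1})$. This point is within level-$(k+1)$ distance 1 of $v_0$, and its unscaled time lies between $(T_k-1)Y_k$ and $t$. If $\mu\ne0$ in $\overline w_0(v_0)$, we can iterate this for all $k$, which is impossible once $Y_k>t$.

**Lower evolution.** Suppose $\mu=0$ in $\underline w_k(v_k)$, with $v_k$ located as above. The level-$(k+1)$ tile with corner $v_k-(0,192\delta'Q)$ is rich. So it contains the midpoint $v_{k+1}$ of a complete processor.

We claim that $\mu=0$ in $\underline w_{k+1}(v_{k+1})$. If not, Lemma 4 and clause 7 give a bottom tile in row $T$ all of whose points write $\top$ to $\mu$. Let $y$ be its corner, which is within distance 8 of $v_{k+1}$. By induction on $j$ and (G), $\mu$ contains $(0,n(j-1))$ throughout row $j$ of $y+\Sigma_0$. But $v_k\in y+\Sigma_0$, a contradiction.

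The point $v_{k+1}$ is within level-$(k+1)$ distance 1 of $v_0$, and its unscaled time is at most $t-Y_k$. If $\mu=0$ in $\underline w_0(v_0)$, iteration therefore reaches a point of nonpositive time with $\mu=0$. This is impossible, since lower words equal $\top$ at such times.

By Lemma 5, for every $t\ge1$,
$$\mathbb P^{\mathbf 0}(\xi_{t-1}\in\mathcal E)\le\tfrac14,\qquad \mathbb P^{\mathbf 1}(\xi_{t-1}\in\mathcal E)\ge\tfrac34 .$$
Subsequential Cesàro limits of the laws of the two chains are invariant. Since $\mathcal E$ depends on finitely many sites, they give it probability at most $\frac14$ and at least $\frac34$ respectively. So they are distinct. ∎
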